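\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\tD}{\widetilde{\mathcal D}}
\newcommand{\bPsi}{\overline\Psi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
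\DeclareMathOperator{\Grk}{Grk}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Dim}{Dim}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\AC}{AC}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Goldie ranks of primitive ideals]{Goldie ranks of primitive ideals: cells and scale factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{17B35, 22E47, 16P50}
\keywords{Primitive ideal, Goldie rank, completely prime ideal, cell, coherent family, Dixmier algebra}

\begin{abstract}
Let $\g$ be a complex semisimple Lie algebra. Joseph showed that the Goldie ranks of the primitive quotients of $U(\g)$ are the values of certain polynomials, and he found these polynomials up to scalar factors. We determine the scalars, for every $\g$ and every infinitesimal character. This gives a finite formula for the Goldie rank of an arbitrary primitive ideal in terms of Kazhdan--Lusztig polynomials, and hence a numerical criterion for a primitive ideal to be completely prime. The formula comes from a theorem that also covers Harish-Chandra modules of real groups: the Goldie rank of the algebra of ad-finite endomorphisms of an irreducible module equals its Bernstein degree divided by the greatest common divisor of the Bernstein degrees in its cell.
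\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and goals}
Let $I$ be a primitive ideal in the enveloping algebra $U$ of a complex semisimple Lie algebra $\g$. The ring of fractions of $U/I$ is a matrix algebra over a skew field, and the size of the matrices is the Goldie rank of $U/I$. It equals $1$ exactly when $I$ is completely prime. In \cite{J1,J2}, Joseph discovered that the Goldie rank depends polynomially on the infinitesimal character. He also expressed the polynomial through characters of highest weight modules, up to a scalar.

These polynomials underlie the classification of primitive ideals \cite{BV1,BV2} and the counting of special unipotent representations by Barbasch, Ma, Sun and Zhu \cite{BMSZ}. For both purposes the scalar is immaterial, and in \cite[Section 3]{BMSZ} the polynomial of a left cell is only defined up to a multiple. Without the scalar, however, the polynomial does not give the Goldie rank of any ideal, and it does not tell which ideals are completely prime. The latter question is the algebraic side of the orbit method, because the ideals attached to coadjoint orbits and their covers, special unipotent ideals among them, are completely prime. See \cite{V2,Mc,LMM}.

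Finding the scalars is Joseph's scale factor problem \cite{J3,J4}. The following is known.
\begin{itemize}
\item In type $A$, M{\oe}glin \cite{Mo} classified the completely prime ideals, and the Goldie ranks are determined by the work of Premet \cite{Pr} and Brundan \cite{Br}.
\item In general, $I$ corresponds to an irreducible finite-dimensional module $V$ of a finite $W$-algebra. The Goldie rank is at most $\dim V$ by Losev \cite{L1}. Premet \cite{Pr} showed that it divides $\dim V$, and that the two numbers can differ.
\item For integral infinitesimal character, Losev \cite{L2} proved that the two numbers agree and computed them. He assumes a hypothesis on one-dimensional modules, which he verifies for the classical types.
\item For arbitrary infinitesimal character, Losev and Panin \cite{LP} improved the upper bound to $\dim V/d_V$, where $d_V$ is the index of an Azumaya algebra on a cover of a nilpotent orbit.
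\end{itemize}
To our knowledge, no general formula has been available for non-integral infinitesimal character outside type $A$. This is the range in which many unipotent ideals lie.

The present paper has three goals.
\begin{enumerate}[label=(\alph*)]
\item The first is to solve the scale factor problem for all $\g$ and all infinitesimal characters (Theorem \ref{thm:prim}). The answer and its proof are independent of the type of $\g$.
\item The second is to place the answer in a general statement about cells (Theorem \ref{thm:cell}), which applies equally to irreducible representations of real groups.
\item The third is to compare non-integral with integral infinitesimal character (Theorem \ref{thm:red}), and to give closed formulas for maximal ideals with regular infinitesimal character (Corollary \ref{cor:max}).
\end{enumerate}
Our formula is a greatest common divisor of finitely many explicit numbers. We do not decide whether it always agrees with the upper bound of \cite{LP}.

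\subsection{Approach}
Let $G$ be the simply connected group with Lie algebra $\g$. The Goldie rank of $U/I$ is detected by a uniform right ideal, which is in general not $G$-stable. Kazhdan--Lusztig theory, on the other hand, describes only the $G$-equivariant modules, that is, Harish-Chandra bimodules. It gives the ratios of their ranks, and this is why a scalar remains undetermined.

The main step is to show that the ranks of the equivariant modules have greatest common divisor $1$. We first degenerate a uniform right ideal to a right ideal of the same rank that is stable under a Borel subgroup. This ideal defines a bundle of modules on the flag variety. The class of a point of the flag variety is an integral combination of line bundles. So the rank of the fibre is an integral combination of the ranks of cohomology groups, and these groups are $G$-equivariant.

The model for this argument is Merkurjev's theorem \cite{Me} that the equivariant $K$-group of a variety surjects onto the ordinary one when the group is simply connected. Equivariant $K$-theory also enters \cite{LP}, where it is applied on a cover of the nilpotent orbit. Here it is applied to the noncommutative algebra itself, which is what produces an equality.

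The second step identifies ranks with Bernstein degrees, up to a constant. For highest weight modules this proportionality goes back to Joseph \cite{J1,J2}, building on \cite{JS}. We give a direct proof in a wider setting, using only the polynomial growth of $\C[G]$.

\subsection{Organization}
The results are stated in Section \ref{sec:main}. Section \ref{sec:dix} collects generalities on Dixmier algebras, and Section \ref{sec:equiv} proves the statement on equivariant modules. In Section \ref{sec:cells} we relate ranks to cells and prove Theorem \ref{thm:cell}. Primitive ideals are treated in Section \ref{sec:prim}, and the reduction to integral infinitesimal character in Section \ref{sec:red}.

\section{The main results}\label{sec:main}

\subsection{Lie algebra notation}
Fix a Borel subgroup $B\subset G$ and a Cartan subalgebra $\h$ of its Lie algebra. Let $\Delta^+\subset\Delta\subset\h^*$ be the positive roots and the roots, and $\rho$ half the sum of the positive roots. Let $P$ be the weight lattice, with fundamental weights $\omega_i$. The letters $F$ and $F'$ always denote finite-dimensional $\g$-modules, or equivalently $G$-modules.

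A nonzero finitely generated $U$-module $Y$ has a Gelfand--Kirillov dimension $\Dim Y$ and a Bernstein degree $e(Y)$, which is a positive integer. Tensoring with $F\neq 0$ preserves the first and multiplies the second by $\dim F$ (see \cite{V1} or \cite[Kapitel 8]{Ja}). For $\g$-modules $Y$ and $Z$, let $\cL(Y,Z)$ be the space of $\ad(\g)$-finite linear maps from $Y$ to $Z$. The Goldie rank of a prime Noetherian ring $\cD$ is written $\Grk\cD$.

\subsection{Goldie ranks and cells}

\begin{defn}
A simple $\g$-module $X$ is called translation finite if $F\otimes X$ has finite length for every $F$. Its cell $\cC(X)$ is the set of isomorphism classes of those simple subquotients $Y$ of the modules $F\otimes X$ for which $\Dim Y=\Dim X$.
\end{defn}

Simple highest weight modules are translation finite. So are the irreducible Harish-Chandra modules of a connected semisimple Lie group with finite center. The word ``cell'' is borrowed from the right cells and Harish-Chandra cells of these two settings (see \cite[Sections 3 and 4]{BMSZ}), except that we include all translates. The algebra $\cL(X,X)$ is prime and Noetherian (Lemma \ref{lem:finite}), and it contains $U/\Ann X$.

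\begin{thm}\label{thm:cell}
For every translation finite simple $\g$-module $X$,
\[
\Grk\cL(X,X)=\frac{e(X)}{\gcd\{e(Y)\mid Y\in\cC(X)\}}.
\]
In particular, $\cL(X,X)$ is a domain if and only if $e(X)$ divides $e(Y)$ for all $Y\in\cC(X)$.
\end{thm}

Write $\AC(Y)$ for the associated cycle of $Y$, namely the cycle of dimension $\Dim Y$ in $\g^*$ defined by a good filtration.

\begin{cor}\label{cor:AC}
The cycles $\AC(Y)$, $Y\in\cC(X)$, generate an infinite cyclic group. If $Z$ is its effective generator, then
\[
\AC(Y)=\Grk\cL(Y,Y)\cdot Z\qquad\text{for all }Y\in\cC(X).
\]
\end{cor}

\subsection{Goldie ranks of primitive ideals}\label{subsec:prim}
Fix a coset $\Lambda\subset\h^*$ of $P$. Let $\Delta(\Lambda)$ be the system of roots $\alpha$ with $\la\check\alpha,\Lambda\ra\subset\Z$. Let $W(\Lambda)$ be its Weyl group, with length function $\ell$ and longest element $w_0$. An element $\nu\in\Lambda$ is dominant if $\la\check\alpha,\nu\ra\geq0$ for all $\alpha\in\Delta(\Lambda)\cap\Delta^+$. It is regular if $\la\check\alpha,\nu\ra\neq0$ for all roots $\alpha$.

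Let $M(\nu)$ and $L(\nu)$ be the Verma module and the simple module of highest weight $\nu-\rho$. For $w\in W(\Lambda)$ consider the coherent family
\[
\bPsi_w(\nu):=\sum_{y\in W(\Lambda)}a(w,y)\,[M(y\nu)],\qquad
a(w,y):=(-1)^{\ell(w)+\ell(y)}P_{w_0y,\,w_0w}(1)\qquad(\nu\in\Lambda).
\]
Here the $P_{y,w}$ are the Kazhdan--Lusztig polynomials of $W(\Lambda)$. If $\nu$ is dominant, then $\bPsi_w(\nu)$ is either $[L(w\nu)]$ or $0$, and it is $[L(w\nu)]$ when $\nu$ is also regular. See \cite{So} and \cite[Section 3]{BMSZ}.

Each left cell of $W(\Lambda)$ contains exactly one Duflo involution $d$ (also called a distinguished involution \cite{Lu}). Every primitive ideal of $U$ has the form
\begin{equation}\label{eq:I}
I(d,\lambda):=\Ann L(d\lambda),\qquad \lambda\in\Lambda\text{ dominant},\quad\bPsi_d(\lambda)\neq0,
\end{equation}
for some $\Lambda$ and some Duflo involution $d\in W(\Lambda)$. See \cite{Du} and \cite[Kapitel 7]{Ja}.

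Fix $\xi\in\h$ such that $\la\xi,\alpha\ra$ is real and positive for all $\alpha\in\Delta^+$, for instance half the sum of the positive coroots. Given $d$, let $m\geq0$ be the least integer for which $\sum_ya(d,y)\la\xi,y\nu\ra^m$ is not identically zero in $\nu$. For $x$ in the right cell $\mathcal R(d)$ of $d$, define the polynomial
\begin{equation}\label{eq:q}
q_x(\nu):=\sum_{y\in W(\Lambda)}a(x,y)\,\la\xi,y\nu\ra^m.
\end{equation}

\begin{thm}\label{thm:prim}
The numbers $q_x(\nu)$, where $x\in\mathcal R(d)$ and $\nu\in\Lambda$, generate a group $\gamma_d\Z$ with $\gamma_d>0$. For every primitive ideal as in \eqref{eq:I},
\[
\Grk\bigl(U/I(d,\lambda)\bigr)=\frac{q_d(\lambda)}{\gamma_d}.
\]
In particular, $I(d,\lambda)$ is completely prime if and only if $q_d(\lambda)=\gamma_d$. The group $\gamma_d\Z$ is already generated by the finitely many numbers
\[
q_x\Bigl(\lambda+\sum_ik_i\omega_i\Bigr),\qquad x\in\mathcal R(d),\quad k_i\in\Z_{\geq0},\quad\sum_ik_i\leq m.
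\]
\end{thm}

\subsection{Reduction to integral infinitesimal character}
Let $\g_\Lambda$ be the semisimple Lie algebra with root system $\Delta(\Lambda)$. Its Cartan subalgebra $\h_\Lambda\subset\h$ is the span of the coroots of $\Delta(\Lambda)$. Let $P_\Lambda$ be its weight lattice, and write $\nu\mapsto\nu'$ for restriction to $\h_\Lambda$. The image of $\Lambda$ is a coset of a subgroup of finite index $N_\Lambda$ in $P_\Lambda$.

The index $N_\Lambda$ is the order of the torsion subgroup of the coroot lattice of $\g$ modulo that of $\g_\Lambda$. It is $1$ in type $A$ and a power of $2$ in the other classical types. In general it has no prime factor larger than $5$.

The pair $(d,\lambda')$ defines a primitive ideal $I_\Lambda(d,\lambda')$ of $U(\g_\Lambda)$, whose infinitesimal character is integral.

\begin{thm}\label{thm:red}
There is a positive integer $n(\Lambda,d)$, independent of $\lambda$, such that
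\[
\Grk\bigl(U/I(d,\lambda)\bigr)=\frac{\Grk\bigl(U(\g_\Lambda)/I_\Lambda(d,\lambda')\bigr)}{n(\Lambda,d)}.
\]
Every prime factor of $n(\Lambda,d)$ divides $N_\Lambda$.
\end{thm}

\subsection{Maximal ideals with regular infinitesimal character}
For regular dominant $\lambda\in\Lambda$, the maximal ideal with infinitesimal character $\lambda$ is $I(1,\lambda)$. Let $E_\lambda$ be the irreducible finite-dimensional $\g_\Lambda$-module with infinitesimal character $\lambda'$.

\begin{cor}\label{cor:max}
We have $\Grk(U/I(1,\lambda))=\dim E_\lambda/n_\Lambda$, where $n_\Lambda$ is the greatest common divisor of the numbers $\dim E_\nu$ for regular dominant $\nu\in\Lambda$.

Suppose that $\g$ is symplectic or orthogonal, of rank $a+b$. Suppose that $a\geq1$ of the standard coordinates of $\lambda$ lie in $\Z$ and $b\geq1$ of them lie in $\frac12+\Z$. Then $n_\Lambda$ is given by the following table.
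\[
\begin{array}{lll}
\g&\Delta(\Lambda)&n_\Lambda\\ \hline
\mathfrak{sp}_{2(a+b)}&C_a\times D_b&2^{b-1}\\
\mathfrak{so}_{2(a+b)+1}\qquad&B_a\times B_b\qquad&2^{\min(a,b)}\\
\mathfrak{so}_{2(a+b)}&D_a\times D_b&2^{\min(a,b)-1}
\end{array}
\]
\end{cor}

\begin{eg}
Let $\g$ be of type $G_2$ and $\Delta(\Lambda)$ of type $A_1\times A_1$. Let $u$ and $v$ be the values of $\lambda$ on the two positive coroots of $\Delta(\Lambda)$. Then $\Lambda$ consists of the integer pairs $(u,v)$ with $u+v$ odd. For $u,v>0$ the Goldie rank of the maximal ideal is therefore $uv/2$. It equals $1$ at $(1,2)$ and $(2,1)$, which recovers the two known completely prime ideals attached to the eight-dimensional nilpotent orbit.
\end{eg}

\section{Generalities on Dixmier algebras}\label{sec:dix}

\subsection{Ranks}
By a Dixmier algebra we mean an algebra $\cD$ with a homomorphism $U\to\cD$, such that $\ad(\g)$ acts locally finitely on $\cD$ and $\cD$ is a finitely generated right $U$-module. The adjoint action integrates to an action of $G$ by automorphisms. There is a finite-dimensional $G$-stable subspace $E$ with $\cD=EU=UE$, so $\cD$ is left and right Noetherian.

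Assume that $\cD$ is prime. By Goldie's theorem it has a two-sided ring of fractions $\cQ$, which is simple Artinian (see \cite[Chapter 2]{MR}). All $\cD$-modules below are finitely generated right modules. The rank $\rk N$ of a $\cD$-module $N$ is the length of $N\otimes_\cD\cQ$. It is additive in exact sequences, $\rk\cD=\Grk\cD$, and a uniform right ideal has rank $1$.

\begin{lem}\label{lem:goldie}
\begin{enumerate}[label=(\alph*)]
\item If $\rk N=b\cdot\Grk\cD$, then $N$ contains a free submodule on $b$ generators.
\item Let $N\subset N'\subset\cD^k$ be submodules with $\rk N<\rk N'$. Then some $\cD$-linear map $\cD^k\to\cD$ vanishes on $N$ but not on $N'$.
\end{enumerate}
\end{lem}

\begin{proof}
In (a), $N\otimes\cQ$ is free on $b$ generators. Clearing denominators on the right gives a basis that comes from $N$. In (b), the semisimplicity of $\cQ$ gives a row vector in $\cQ^k$ that kills $N\cQ$ but not $N'\cQ$. Clear its denominators on the left.
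\end{proof}

\subsection{Hilbert functions}
Let $(U_k)$ be the standard filtration of $U$. Since $E$ is $G$-stable, $U_kE=EU_k$. Choose $c\geq1$ with $E\cdot E\subset U_cE$, and put
\[
\cD_k:=U_k\cdot1+U_{k-c}E.
\]
These subspaces are finite-dimensional and $G$-stable, they form a good filtration of the $U$-module $\cD$, and $\cD_k\cD_l\subset\cD_{k+l}$. The Rees algebra $\tD:=\bigoplus_k\cD_kz^k$ is a finite module over the Rees algebra of $U$, so it is Noetherian. For a graded $\tD$-module $H=\bigoplus_kH_k$, let $H^\circ$ be the $\cD$-module $H/H(z-1)$.

\begin{lem}\label{lem:hilb}
For every finitely generated graded right $\tD$-module $H$,
\[
\lim_{k\to\infty}\frac{\dim H_k}{\dim\cD_k}=\frac{\rk H^\circ}{\Grk\cD}.
\]
\end{lem}

\begin{proof}
Let $s=\Dim\cD$, so that $\dim\cD_k$ is a polynomial of degree $s$ for large $k$. For a $\cD$-module $N$, let $e_s(N)$ be its Bernstein degree as a $U$-module if $\Dim N=s$, and $0$ otherwise. This function is additive. If $u\in\cD$ is regular, then $u\cD\cong\cD$, whence $e_s(\cD/u\cD)=0$. So $e_s$ vanishes on modules of rank $0$, and it induces an additive function on finitely generated $\cQ$-modules. Therefore
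\[
e_s(N)/e_s(\cD)=\rk N/\Grk\cD.
\]

The $z$-torsion submodule of $H$ is finitely generated over $\tD/z^j\tD$ for some $j$. Its Hilbert function is thus $O(k^{s-1})$, and does not contribute to the limit. The quotient of $H$ by this submodule is the Rees module of a good filtration of $H^\circ$. Hence the limit equals $e_s(H^\circ)/e_s(\cD)$.
\end{proof}

\subsection{Algebras of ad-finite maps}
For all $\g$-modules $Y$ and $Z$ we have
\begin{gather}
\Hom_G(F,\cL(Y,Z))=\Hom_\g(F\otimes Y,Z)=\Hom_\g(Y,F^*\otimes Z),\label{eq:adj}\\
\cL(Y,F\otimes Z)=F\otimes\cL(Y,Z)=\cL(F^*\otimes Y,Z).\label{eq:tens}
\end{gather}
The action of $G$ on these spaces respects composition.

Let $X$ be a translation finite simple module. Denote by $\cM(X)$ the category of subquotients of the modules $F\otimes X$. It is stable under tensoring with finite-dimensional modules, and its simple objects are translation finite.

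\begin{lem}\label{lem:finite}
For $Y,Z\in\cM(X)$, the space $\cL(Y,Z)$ is finitely generated as a left and as a right $U$-module. The algebra $\cL(X,X)$ is a prime Dixmier algebra.
\end{lem}

\begin{proof}
Homomorphisms between $\g$-modules of finite length form a finite-dimensional space, by Schur's lemma. So $\cL(Y,Z)$ has finite $G$-multiplicities by \eqref{eq:adj}. On each side it is annihilated by an ideal of finite codimension in the center of $U$. A Harish-Chandra bimodule with these two properties has finite length, and hence is finitely generated on either side (see \cite[Section 5]{BG} or \cite[Kapitel 6]{Ja}). The algebra $\cL(X,X)$ is prime because $X$ is a faithful simple module for it.
\end{proof}

\section{Ranks of equivariant modules}\label{sec:equiv}

Let $\cD$ be a prime Dixmier algebra. A $\cD$-module $N$ is $G$-equivariant if it carries a rational action of $G$ for which $N\otimes\cD\to N$ is a $G$-map. We use the same terminology for $B$ and for $\tD$. The purpose of this section is to prove the following.

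\begin{thm}\label{thm:gcd}
The ranks of the finitely generated $G$-equivariant $\cD$-modules have greatest common divisor $1$.
\end{thm}

\subsection{Degeneration to a Borel fixed point}

\begin{lem}\label{lem:borel}
There is a $B$-stable graded right ideal $\widetilde N\subset\tD$ such that
\[
\lim_{k\to\infty}\frac{\dim\widetilde N_k}{\dim\cD_k}=\frac1{\Grk\cD}.
\]
\end{lem}

\begin{proof}
Let $N$ be a uniform right ideal of $\cD$, and put $n_k=\dim(N\cap\cD_k)$. Lemma \ref{lem:hilb}, applied to $\bigoplus_k(N\cap\cD_k)z^k$, shows that $n_k/\dim\cD_k$ tends to $1/\Grk\cD$.

Let $Z_k$ be the set of tuples $(N_0,\dots,N_k)$ of subspaces $N_j\subset\cD_j$ such that
\[
\dim N_j=n_j,\qquad N_j\cD_l\subset N_{j+l}\quad\text{whenever }j+l\leq k.
\]
This is a closed $G$-stable subvariety of a product of Grassmannians. It is nonempty, since it contains $(N\cap\cD_j)_{j\leq k}$. By Borel's fixed point theorem, $Z_k^B$ is nonempty, and it is compact in the classical topology. Forgetting the last subspace maps $Z_{k+1}^B$ continuously to $Z_k^B$. An inverse limit of nonempty compact Hausdorff spaces is nonempty. A point $(N_j)_{j\geq0}$ of the limit gives the required ideal $\widetilde N=\bigoplus_jN_jz^j$.
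\end{proof}

\subsection{Cohomology on the flag variety}
For a rational $B$-module $N$, let $\mathrm H^i(N)$ be the $i$-th cohomology group of the associated sheaf on $G/B$. It is a rational $G$-module, and it vanishes for $i>\dim G/B$. The sheaf associated to the $G$-module $\tD$ is the trivial sheaf of algebras $\mathcal O_{G/B}\otimes\tD$. So if $N$ is a $B$-equivariant graded $\tD$-module, then $\mathrm H^i(N)$ is a $G$-equivariant graded $\tD$-module. Its component of degree $k$ is $\mathrm H^i(N_k)$.

\begin{lem}\label{lem:fg}
If $N$ is finitely generated over $\tD$, then so is each $\mathrm H^i(N)$.
\end{lem}

\begin{proof}
We use descending induction on $i$, for all $N$ at once. Choose an exact sequence
\[
0\to N'\to E'\otimes\tD\to N\to0
\]
of $B$-equivariant graded modules, where $E'$ is a finite-dimensional graded $B$-module. As $\tD$ is Noetherian, $N'$ is finitely generated. In the exact sequence
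\[
\mathrm H^i(E')\otimes\tD\longrightarrow\mathrm H^i(N)\longrightarrow\mathrm H^{i+1}(N'),
\]
the first term is finitely generated because $G/B$ is projective, and the last one is finitely generated by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gcd}]
Since $G$ is simply connected, the Grothendieck group of coherent sheaves on $G/B$ is generated by the line bundles associated to the characters $\C_\beta$ of $B$, $\beta\in P$ (Pittie \cite{Pi}, Steinberg \cite{St}). Write the class of the structure sheaf of a point as a finite combination of these line bundles, with coefficients $c_\beta\in\Z$. Multiply this relation by a vector bundle and take Euler characteristics. We obtain
\begin{equation}\label{eq:euler}
\dim E'=\sum_{\beta,i}(-1)^ic_\beta\dim\mathrm H^i(\C_\beta\otimes E')
\end{equation}
for every finite-dimensional $B$-module $E'$.

Let $\widetilde N$ be as in Lemma \ref{lem:borel}. It is finitely generated, because $\tD$ is Noetherian. By Lemma \ref{lem:fg}, each $H^{\beta,i}:=\mathrm H^i(\C_\beta\otimes\widetilde N)$ is a finitely generated $G$-equivariant graded $\tD$-module. Apply \eqref{eq:euler} to $E'=\widetilde N_k$, divide by $\dim\cD_k$, and let $k\to\infty$. Lemma \ref{lem:hilb} gives
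\[
1=\sum_{\beta,i}(-1)^ic_\beta\,\rk\,(H^{\beta,i})^\circ.
\]
The $\cD$-modules $(H^{\beta,i})^\circ$ are finitely generated and $G$-equivariant, so the theorem follows.
\end{proof}

\section{Cells and Goldie ranks}\label{sec:cells}

In this section $X$ is a translation finite simple module and $\cD=\cL(X,X)$. For $Y\in\cM(X)$, composition makes $\cL(X,Y)$ a $G$-equivariant $\cD$-module, which is finitely generated by Lemma \ref{lem:finite}. Put
\[
r(Y):=\rk\cL(X,Y).
\]
Then $r(X)=\Grk\cD$, and $r(F\otimes Y)=\dim F\cdot r(Y)$ by \eqref{eq:tens}. The functor $\cL(X,-)$ is left exact, so
\begin{equation}\label{eq:subadd}
r(Y)\leq r(Y')+r(Y/Y')\qquad\text{for }Y'\subset Y.
\end{equation}

\subsection{From equivariant modules to $\g$-modules}
We identify $F\otimes\cD$ with $\cL(X,F\otimes X)$. By \eqref{eq:tens}, every $\cD$-linear map $F\otimes\cD\to\cD$ is composition with an element of $\cL(F\otimes X,X)$.

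\begin{lem}\label{lem:NX}
Let $N$ be a $G$-stable $\cD$-submodule of $F\otimes\cD$. Then the span $NX$ of the images of the elements of $N$ is a $\g$-submodule of $F\otimes X$, and $\rk N=r(NX)$.
\end{lem}

\begin{proof}
The first assertion follows from the identity $x\,\psi(v)=(\ad(x)\psi)(v)+\psi(xv)$, where $x\in\g$, $\psi\in N$ and $v\in X$. We have $N\subset\cL(X,NX)\subset F\otimes\cD$. Suppose that $\rk N<r(NX)$. By Lemma \ref{lem:goldie}(b), there is $\varphi\in\cL(F\otimes X,X)$ with $\varphi\circ N=0$ and $\varphi\circ\cL(X,NX)\neq0$. The first condition says that $\varphi$ vanishes on $NX$, which contradicts the second.
\end{proof}

\begin{prop}\label{prop:gcd}
The integers $r(Y)$, $Y\in\cM(X)$, have greatest common divisor $1$.
\end{prop}

\begin{proof}
Every finitely generated $G$-equivariant $\cD$-module has the form $(F\otimes\cD)/N$, with $N$ as in Lemma \ref{lem:NX}. Its rank is $r(F\otimes X)-r(NX)$. Now apply Theorem \ref{thm:gcd}.
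\end{proof}

\subsection{Degree functions}

\begin{defn}
A degree function on $\cM(X)$ is a function $f$ with values in $\R_{\geq0}$ that is additive in short exact sequences and satisfies $f(F\otimes Y)=\dim F\cdot f(Y)$.
\end{defn}

The basic example is the function $e_n$, where $n=\Dim X$. It equals $e(Y)$ if $\Dim Y=n$, and $0$ otherwise.

Let $\cS(X)$ be the set of isomorphism classes of simple submodules of the modules $F\otimes X$. (This relation between simple modules is studied in \cite{MMM}.) If $Y\in\cS(X)$, then $\cS(Y)\subset\cS(X)$. For a simple module $Y$, \eqref{eq:adj} shows that
\begin{equation}\label{eq:S}
Y\in\cS(X)\iff\cL(Y,X)\neq0\iff X\text{ is a quotient of some }F\otimes Y.
\end{equation}
In particular, every member of $\cS(X)$ has dimension $n$, so $\cS(X)\subset\cC(X)$.

We call $X$ \emph{recurrent} if $X\in\cS(Y)$ for every $Y\in\cS(X)$. We will see in Proposition \ref{prop:rec} that this always holds.

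\begin{prop}\label{prop:prop}
Suppose that $X$ is recurrent, and let $f$ be a degree function on $\cM(X)$. Then
\[
r(Y)\,f(X)=r(X)\,f(Y)\qquad\text{for all }Y\in\cM(X).
\]
\end{prop}

\begin{proof}
If $f(X)=0$, then $f=0$. So assume that $f(X)>0$.

We first prove the inequality $\leq$. Put $a=r(X)$ and $b=r(Y)$. The module $\cL(X,Y^a)$ has rank $b\cdot\Grk\cD$. By Lemma \ref{lem:goldie}(a), there is $\varphi\in\cL(X^b,Y^a)$ such that
\begin{equation}\label{eq:inj}
\varphi\circ\psi\neq0\qquad\text{for every nonzero }\psi\in\cL(X,X^b).
\end{equation}

Let $G$ act on $R=\C[G]$ by left translation. Fix a finite-dimensional $G$-stable subspace $R_1\ni1$ that generates $R$ as an algebra, and put $R_k=(R_1)^k$. Then $\dim R_k$ is a polynomial in $k$ for large $k$. The function $g\mapsto g\cdot\varphi$ is a $G$-invariant element of $R_l\otimes\cL(X^b,Y^a)$ for some $l$. Multiplication by it is therefore a homomorphism of $\g$-modules
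\[
\Phi_k\colon R_k\otimes X^b\longrightarrow R_{k+l}\otimes Y^a,\qquad(\Phi_ku)(g)=(g\cdot\varphi)(u(g)).
\]

We claim that $\Phi_k$ is injective. Otherwise its kernel contains some $Y'\in\cS(X)$. Since $X$ is recurrent, \eqref{eq:S} gives a nonzero element
\[
\psi\in\cL(X,Y')\subset R_k\otimes\cL(X,X^b).
\]
View $\psi$ as a function on $G$ with values in $\cL(X,X^b)$. Then $(g\cdot\varphi)\circ\psi(g)=0$ for all $g$, and hence $\varphi\circ(g^{-1}\cdot\psi(g))=0$. By \eqref{eq:inj} this forces $\psi=0$, a contradiction.

It follows that $b\,f(X)\dim R_k\leq a\,f(Y)\dim R_{k+l}$. Letting $k\to\infty$, we get
\begin{equation}\label{eq:leq}
r(Y)\leq\frac{r(X)}{f(X)}\,f(Y).
\end{equation}

Now write $Y=Y_1/Y_2$ with $Y_2\subset Y_1\subset F\otimes X$, and put $Y_3=(F\otimes X)/Y_1$. By \eqref{eq:subadd} and \eqref{eq:leq},
\[
r(X)\dim F\leq r(Y_2)+r(Y)+r(Y_3)\leq\frac{r(X)}{f(X)}\bigl(f(Y_2)+f(Y)+f(Y_3)\bigr)=r(X)\dim F.
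\]
So \eqref{eq:leq} is an equality.
\end{proof}

\subsection{Recurrence}

\begin{lem}\label{lem:CS}
If $X$ is recurrent, then $\cC(X)=\cS(X)$.
\end{lem}

\begin{proof}
Let $Y\in\cC(X)$. Proposition \ref{prop:prop}, applied to $f=e_n$, shows that $r$ is additive and that $r(Y)>0$. So $\cL(X,Y)\neq0$, and there is an exact sequence
\[
0\to K\to F\otimes X\to Y\to0.
\]
Put $N=\cL(X,K)$ and $K_0=NX\subset K$. Lemma \ref{lem:NX} gives $r(K_0)=r(K)$, so $e_n(K/K_0)=0$.

Since $\rk N=r(K)<\rk(F\otimes\cD)$, Lemma \ref{lem:goldie}(b) gives a nonzero $\varphi\in\cL(F\otimes X,X)$ with $\varphi\circ N=0$. Thus $\varphi$ vanishes on $K_0$. By \eqref{eq:adj} there is a nonzero homomorphism
\[
(F\otimes X)/K_0\longrightarrow F'\otimes X
\]
for some $F'$. Every nonzero submodule of $F'\otimes X$ contains a member of $\cS(X)$, and so has $e_n>0$. The homomorphism therefore kills $K/K_0$, and it embeds $Y$ in $F'\otimes X$.
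\end{proof}

\begin{prop}\label{prop:rec}
Every translation finite simple module $X$ is recurrent. Consequently $\cC(Y)=\cC(X)$ for all $Y\in\cC(X)$.
\end{prop}

\begin{proof}
The infinitesimal characters of the simple objects of $\cM(X)$ are represented in a single coset $\Lambda$ of $P$. Fix a regular dominant $\mu\in\Lambda$. For a simple $Y\in\cM(X)$, let $\cS_\mu(Y)$ be the set of members of $\cS(Y)$ with infinitesimal character $\mu$.

We use two facts from \cite[Sections 3 and 4]{BG}. There are only finitely many indecomposable projective functors between two given infinitesimal characters, so $\cS_\mu(Y)$ is finite. Translation from an infinitesimal character in $\Lambda$ to $\mu$ kills no nonzero module, so $\cS_\mu(Y)$ is nonempty.

Choose $X_0\in\cS_\mu(X)$ such that $\cS_\mu(X_0)$ has the least possible cardinality. Let $Y\in\cS(X_0)$, and pick $Y_0\in\cS_\mu(Y)$. Then $\cS_\mu(Y_0)\subset\cS_\mu(X_0)$, and equality holds by minimality. Hence $X_0\in\cS(Y_0)\subset\cS(Y)$. This shows that $X_0$ is recurrent.

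By \eqref{eq:S} we have $X\in\cC(X_0)$, so $X\in\cS(X_0)$ by Lemma \ref{lem:CS}. For any $Y\in\cS(X)\subset\cS(X_0)$ we then have $X\in\cS(X_0)\subset\cS(Y)$. Thus $X$ is recurrent. The last assertion now follows from Lemma \ref{lem:CS}.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:cell} and Corollary \ref{cor:AC}}
Propositions \ref{prop:gcd}, \ref{prop:prop} and \ref{prop:rec} combine to give the following.

\begin{thm}\label{thm:degree}
Let $X$ be a translation finite simple module, and let $f$ be a degree function on $\cM(X)$ with $f(X)>0$. Then the values of $f$ on the simple objects of $\cM(X)$ generate the group
\[
\frac{f(X)}{\Grk\cL(X,X)}\,\Z.
\]
A simple object $Y$ satisfies $f(Y)>0$ if and only if $Y\in\cC(X)$.
\end{thm}

\begin{proof}
We have $f=\frac{f(X)}{r(X)}\,r$, and the values of $r$ generate $\Z$. Since $f$ is additive, it is enough to take its values on simple objects. The last assertion holds because $f$ and $e_n$ are both positive multiples of $r$.
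\end{proof}

Theorem \ref{thm:cell} is the case $f=e_n$.

For Corollary \ref{cor:AC}, note that the multiplicity along an irreducible subvariety of $\g^*$ of dimension $n$ is a degree function. So $\AC(Y)=r(Y)\cdot\AC(X)/r(X)$ for $Y\in\cC(X)$. These cycles generate the same group as $\AC(X)/r(X)$, by Proposition \ref{prop:gcd}. Finally, since $\cC(Y)=\cC(X)$, Theorem \ref{thm:cell} for $Y$ shows that $\Grk\cL(Y,Y)=r(Y)$.

\section{Goldie ranks of primitive ideals}\label{sec:prim}

We keep the notation of Section \ref{subsec:prim}.

\subsection{Known results}
We need the following from the classical theory.

\begin{prop}[Joseph {\cite{J1}}; see also {\cite[Kapitel 12]{Ja}}]\label{prop:joseph}
Let $d\in W(\Lambda)$ be a Duflo involution.
\begin{enumerate}[label=(\alph*)]
\item If $\mu\in\Lambda$ is regular dominant, then $U/I(d,\mu)$ and $\cL(L(d\mu),L(d\mu))$ have the same ring of fractions.
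\item There is a polynomial $p_d$ on $\h^*$ such that $\Grk(U/I(d,\lambda))=p_d(\lambda)$ for all dominant $\lambda\in\Lambda$ with $\bPsi_d(\lambda)\neq0$.
\end{enumerate}
\end{prop}

The group $W(\Lambda)$ acts on coherent families through their argument. Write $x\preceq w$ if $\bPsi_x$ lies in the smallest subrepresentation that contains $\bPsi_w$ and is spanned by some of the families $\bPsi_y$. The equivalence classes of this preorder are the right cells \cite[Section 3.4]{BMSZ}.

\begin{lem}\label{lem:right}
Let $\mu\in\Lambda$ be regular dominant. The simple objects of $\cM(L(w\mu))$ are the nonzero $\bPsi_x(\nu)$ with $x\preceq w$ and $\nu\in\Lambda$ dominant.
\end{lem}

\begin{proof}
The class of $F\otimes L(w\mu)$ is the sum of the $\bPsi_w(\mu+\beta)$ over the weights $\beta$ of $F$. Write $\mu+\beta=y^{-1}\nu$ with $y\in W(\Lambda)$ and $\nu$ dominant. Then $\bPsi_w(\mu+\beta)=(y\cdot\bPsi_w)(\nu)$, which is a combination of the $\bPsi_x(\nu)$ with $x\preceq w$.

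Conversely, the wall-crossing functor of a simple reflection $s$ acts on classes by $1+s$. So if $x\preceq w$, then $L(x\mu)$ is a subquotient of an iterated wall-crossing of $L(w\mu)$. Its translate to a dominant $\nu$ has class $\bPsi_x(\nu)$.
\end{proof}

\subsection{A degree function defined by characters}
Fix a Duflo involution $d$ and a regular dominant $\mu\in\Lambda$, and put $X=L(d\mu)$. For $Y\in\cM(X)$ and $t>0$ define
\[
\ch_Y(t):=\sum_{\eta\in\Lambda}\dim Y_\eta\;e^{t\la\xi,\eta\ra}.
\]
The imaginary part of $\la\xi,\eta\ra$ is constant on $\Lambda$. So, up to a factor of modulus $1$ that is independent of $Y$ and tends to $1$ as $t\to0$, this is a sum of non-negative terms. For $Y=\bPsi_x(\nu)$ we have
\begin{equation}\label{eq:ch}
\ch_Y(t)=\frac{A_x(\nu,t)}{\prod_{\alpha\in\Delta^+}2\sinh(t\la\xi,\alpha\ra/2)},\qquad
A_x(\nu,t):=\sum_{y\in W(\Lambda)}a(x,y)\,e^{t\la\xi,y\nu\ra}.
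\end{equation}
In particular, $\ch_Y$ is meromorphic near $t=0$ for every $Y\in\cM(X)$.

Let $k$ be the order of the pole of $\ch_X$ at $0$. By positivity, the pole of $\ch_Y$ has order at most $k$ for all $Y\in\cM(X)$. Hence
\[
f(Y):=\lim_{t\to0^+}t^k\ch_Y(t)
\]
is a degree function on $\cM(X)$, and $f(X)>0$.

\begin{lem}\label{lem:fq}
We have $k=\sharp\Delta^+-m$. There is a constant $c>0$ such that, for every dominant $\nu\in\Lambda$,
\[
f(\bPsi_x(\nu))=\begin{cases}c\,q_x(\nu),&\text{if }x\in\mathcal R(d);\\0,&\text{if }x\preceq d\text{ and }x\notin\mathcal R(d).\end{cases}
\]
\end{lem}

\begin{proof}
Let $x\preceq d$ and let $\nu$ be dominant. By Lemma \ref{lem:right} and \eqref{eq:ch}, $A_x(\nu,t)$ vanishes at $t=0$ to order at least $\sharp\Delta^+-k$. The order is exactly this when $(x,\nu)=(d,\mu)$. The dominant elements of $\Lambda$ are Zariski dense in $\h^*$, so $\sharp\Delta^+-k=m$. The coefficient of $t^m$ in $A_x(\nu,t)$ is $q_x(\nu)/m!$ for $x\in\mathcal R(d)$. This gives the first case, with $c^{-1}=m!\prod_{\alpha\in\Delta^+}\la\xi,\alpha\ra$.

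Suppose that $x\preceq d$ and that $Y=\bPsi_x(\nu)$ has $f(Y)>0$. Then $Y\in\cC(X)$ by Theorem \ref{thm:degree}, and so $X\in\cC(Y)$ by Proposition \ref{prop:rec}. Hence $X$ belongs to $\cM(L(x\mu))$, and Lemma \ref{lem:right} gives $d\preceq x$. Thus $x\in\mathcal R(d)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:prim}}
Let $q$ be a polynomial on $\h^*$ of degree at most $m$, and let $\nu_0\in\Lambda$. Newton's interpolation formula expresses each value of $q$ on $\nu_0+P=\Lambda$ as an integral combination of the values
\[
q\Bigl(\nu_0+\sum_ik_i\omega_i\Bigr),\qquad k_i\in\Z_{\geq0},\quad\sum_ik_i\leq m.
\]
With $\nu_0=\lambda$, this proves the last assertion of the theorem. With $\nu_0=\mu$, it shows that the values of $q$ on $\Lambda$ and its values at dominant elements generate the same group.

By Lemma \ref{lem:right}, Lemma \ref{lem:fq} and Theorem \ref{thm:degree}, the numbers $q_x(\nu)$ with $x\in\mathcal R(d)$ and $\nu\in\Lambda$ therefore generate $\gamma_d\Z$, where
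\[
\gamma_d=\frac{q_d(\mu)}{\Grk\cL(X,X)}>0.
\]
By its description as the positive generator of this group, $\gamma_d$ does not depend on $\mu$. Proposition \ref{prop:joseph} now shows that the polynomials $p_d$ and $q_d/\gamma_d$ agree at every regular dominant $\mu\in\Lambda$. These points are Zariski dense, so $p_d=q_d/\gamma_d$. This proves the theorem. \qed

\section{Reduction to integral infinitesimal character}\label{sec:red}

\subsection{Proof of Theorem \ref{thm:red}}
The integers $a(x,y)$, the cells and the Duflo involutions depend only on the Coxeter group $W(\Lambda)$. So they are the same for $(\g,\Lambda)$ and for $(\g_\Lambda,P_\Lambda)$.

Write $\xi=\xi'+\xi''$, where $\xi'\in\h_\Lambda$ and $\xi''$ is annihilated by $\Delta(\Lambda)$. Then $\xi'$ is real and positive on the positive roots of $\g_\Lambda$, and
\[
A_x(\nu,t)=e^{t\la\xi'',\nu\ra}\sum_{y\in W(\Lambda)}a(x,y)\,e^{t\la\xi',y\nu'\ra}.
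\]
Let $q'_x$ and $\gamma'_d$ be the objects of Theorem \ref{thm:prim} for $(\g_\Lambda,P_\Lambda,\xi')$. Comparing the terms of lowest order in $t$, we see that the integer $m$ is the same for both Lie algebras, and that $q_x(\nu)=q'_x(\nu')$ for $x\in\mathcal R(d)$. It follows that $\gamma_d\in\gamma'_d\Z$. The formula of the theorem thus holds with $n(\Lambda,d)=\gamma_d/\gamma'_d$.

Let $p$ be a prime that does not divide $N_\Lambda$. The polynomials $q'_x/\gamma'_d$ take integer values on $P_\Lambda$, and at least one of these values is prime to $p$. They have rational coefficients, so their values modulo $p$ are periodic under $p^jP_\Lambda$ for some $j$. The image of $\Lambda$ is a coset of a subgroup of index prime to $p$, so it meets every coset of $p^jP_\Lambda$. Hence some $q_x(\nu)/\gamma'_d$ with $\nu\in\Lambda$ is prime to $p$. Therefore $p$ does not divide $n(\Lambda,d)$. \qed

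\subsection{Proof of Corollary \ref{cor:max}}
The right cell of $d=1$ is $\{1\}$, and $a(1,y)=(-1)^{\ell(y)}$. So $q_1$ is a skew polynomial of least degree for $W(\Lambda)$. It is thus proportional to the product of the positive coroots of $\Delta(\Lambda)$. By Weyl's dimension formula, $q_1(\nu)$ is a fixed multiple of $\dim E_\nu$ for regular dominant $\nu$. The first assertion now follows from Theorem \ref{thm:prim}.

For the table, we use that the dimensions of the genuine representations of $\mathrm{Spin}(N)$ have greatest common divisor $2^{\lfloor(N-1)/2\rfloor}$. Indeed, a spin or half-spin representation has this dimension. So does every genuine irreducible representation of the preimage of the diagonal subgroup of $\mathrm{SO}(N)$. In type $B$ the genuine representations are those whose infinitesimal character has coordinates in $\Z$. In type $D$ they are those with coordinates in $\frac12+\Z$.

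In the symplectic case,
\[
\Lambda=\Z^a\times(\tfrac12+\Z)^b.
\]
The factor $C_a$ then contributes $1$ to the greatest common divisor, and the factor $D_b$ contributes $2^{b-1}$.

In the orthogonal cases $P$ contains $(\frac12,\dots,\frac12)$, so
\[
\Lambda=\bigl(\Z^a\times(\tfrac12+\Z)^b\bigr)\cup\bigl((\tfrac12+\Z)^a\times\Z^b\bigr).
\]
On each of the two pieces, one factor of $\g_\Lambda$ acts through genuine representations. The other acts through representations that include the trivial one. Hence $n_\Lambda=\gcd(2^a,2^b)$ for $B_a\times B_b$, and $n_\Lambda=\gcd(2^{a-1},2^{b-1})$ for $D_a\times D_b$. \qed

\begin{thebibliography}{BMSZ}

\bibitem[BMSZ]{BMSZ} D.~Barbasch, J.-J.~Ma, B.~Sun, and C.-B.~Zhu, \emph{Special unipotent representations of real classical groups: counting and reduction}, arXiv:2205.05266.

\bibitem[BV1]{BV1} D.~Barbasch and D.~A.~Vogan, \emph{Primitive ideals and orbital integrals in complex classical groups}, Math. Ann. \textbf{259} (1982), 153--199.

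\bibitem[BV2]{BV2} D.~Barbasch and D.~A.~Vogan, \emph{Primitive ideals and orbital integrals in complex exceptional groups}, J. Algebra \textbf{80} (1983), 350--382.

\bibitem[BG]{BG} J.~N.~Bernstein and S.~I.~Gelfand, \emph{Tensor products of finite and infinite dimensional representations of semisimple Lie algebras}, Compos. Math. \textbf{41} (1980), 245--285.

\bibitem[Br]{Br} J.~Brundan, \emph{M{\oe}glin's theorem and Goldie rank polynomials in Cartan type $A$}, Compos. Math. \textbf{147} (2011), 1741--1771.

\bibitem[Du]{Du} M.~Duflo, \emph{Sur la classification des id\'eaux primitifs dans l'alg\`ebre enveloppante d'une alg\`ebre de Lie semi-simple}, Ann. of Math. \textbf{105} (1977), 107--120.

\bibitem[Ja]{Ja} J.~C.~Jantzen, \emph{Einh\"ullende Algebren halbeinfacher Lie-Algebren}, Springer, Berlin, 1983.

\bibitem[J1]{J1} A.~Joseph, \emph{Goldie rank in the enveloping algebra of a semisimple Lie algebra. I}, J. Algebra \textbf{65} (1980), 269--283.

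\bibitem[J2]{J2} A.~Joseph, \emph{Goldie rank in the enveloping algebra of a semisimple Lie algebra. II}, J. Algebra \textbf{65} (1980), 284--306.

\bibitem[J3]{J3} A.~Joseph, \emph{Goldie rank in the enveloping algebra of a semisimple Lie algebra. III}, J. Algebra \textbf{73} (1981), 295--326.

\bibitem[J4]{J4} A.~Joseph, \emph{A sum rule for scale factors in the Goldie rank polynomials}, J. Algebra \textbf{118} (1988), 276--311.

\bibitem[JS]{JS} A.~Joseph and L.~W.~Small, \emph{An additivity principle for Goldie rank}, Israel J. Math. \textbf{31} (1978), 105--114.

\bibitem[L1]{L1} I.~Losev, \emph{Quantized symplectic actions and $W$-algebras}, J. Amer. Math. Soc. \textbf{23} (2010), 35--59.

\bibitem[L2]{L2} I.~Losev, \emph{Dimensions of irreducible modules over $W$-algebras and Goldie ranks}, Invent. Math. \textbf{200} (2015), 849--923.

\bibitem[LMM]{LMM} I.~Losev, L.~Mason-Brown, and D.~Matvieievskyi, \emph{Unipotent ideals and Harish-Chandra bimodules}, arXiv:2108.03453.

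\bibitem[LP]{LP} I.~Losev and I.~Panin, \emph{Goldie ranks of primitive ideals and indexes of equivariant Azumaya algebras}, Mosc. Math. J. \textbf{21} (2021), 383--399.

\bibitem[Lu]{Lu} G.~Lusztig, \emph{Cells in affine Weyl groups. II}, J. Algebra \textbf{109} (1987), 536--548.

\bibitem[MMM]{MMM} M.~Mackaay, V.~Mazorchuk, and V.~Miemietz, \emph{Applying projective functors to arbitrary holonomic simple modules}, J. Lond. Math. Soc. (2) \textbf{110} (2024).

\bibitem[MR]{MR} J.~C.~McConnell and J.~C.~Robson, \emph{Noncommutative Noetherian rings}, Grad. Stud. Math., vol.~30, Amer. Math. Soc., 2001.

\bibitem[Mc]{Mc} W.~M.~McGovern, \emph{Completely prime maximal ideals and quantization}, Mem. Amer. Math. Soc. \textbf{108} (1994), no.~519.

\bibitem[Me]{Me} A.~S.~Merkurjev, \emph{Comparison of the equivariant and the standard $K$-theory of algebraic varieties}, St. Petersburg Math. J. \textbf{9} (1998), 815--850.

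\bibitem[M{\oe}]{Mo} C.~M{\oe}glin, \emph{Id\'eaux compl\`etement premiers de l'alg\`ebre enveloppante de $\mathfrak{gl}_n(\C)$}, J. Algebra \textbf{106} (1987), 287--366.

\bibitem[Pi]{Pi} H.~V.~Pittie, \emph{Homogeneous vector bundles on homogeneous spaces}, Topology \textbf{11} (1972), 199--203.

\bibitem[Pr]{Pr} A.~Premet, \emph{Enveloping algebras of Slodowy slices and Goldie rank}, Transform. Groups \textbf{16} (2011), 857--888.

\bibitem[So]{So} W.~Soergel, \emph{Kategorie $\mathcal O$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe}, J. Amer. Math. Soc. \textbf{3} (1990), 421--445.

\bibitem[St]{St} R.~Steinberg, \emph{On a theorem of Pittie}, Topology \textbf{14} (1975), 173--177.

\bibitem[V1]{V1} D.~A.~Vogan, \emph{Gelfand--Kirillov dimension for Harish-Chandra modules}, Invent. Math. \textbf{48} (1978), 75--98.

\bibitem[V2]{V2} D.~A.~Vogan, \emph{Dixmier algebras, sheets, and representation theory}, Operator algebras, unitary representations, enveloping algebras, and invariant theory, Progr. Math., vol.~92, Birkh\"auser, 1990, pp.~333--395.

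\end{thebibliography}

\end{document}
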